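\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Sm}{\mathcal Sm}
\newcommand{\Op}{\mathcal Op}
\newcommand{\BO}{\mathbf{BO}}
\newcommand{\LZ}{L_{Z}}
\newcommand{\LN}{L_{N}}
\newcommand{\Lb}{L_{\mathrm{bir}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\colim}{\operatornamewithlimits{colim}}

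\begin{document}

\title{On connected motivic spaces and the Zariski topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an infinite perfect field we compare the unstable motivic homotopy category with the homotopy theory of $\Aff^{1}$-invariant Zariski sheaves on the open subschemes of affine spaces. We prove that the connected objects of the second theory embed fully faithfully in the first. The image consists exactly of the connected motivic spaces whose birational localization is constant. It contains every $\Aff^{1}$-connected smooth variety and every $T$-suspension. For sheaves of $S^{1}$-spectra no connectivity hypothesis is needed, so every homotopy invariant Mayer-Vietoris theory on the open subschemes of affine spaces extends to all smooth schemes with Nisnevich descent. We also show that inverting the quaternionic projective line forces $\Aff^{1}$-invariance.
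\end{abstract}

\maketitle

\section{Introduction}

Panin and Walter \cite{PW} represented hermitian $K$-theory by a spectrum $\BO^{\mathit{fin}}$ whose spaces are finite unions of real and quaternionic Grassmannians, with a sphere made from the quaternionic projective line $HP^{1}$. These Grassmannians are glued in the Zariski topology from open subschemes of affine spaces. So are the spaces which make up algebraic $K$-theory and algebraic cobordism. Yet the homotopy classes of maps between them are defined by means of all smooth schemes and the Nisnevich topology \cite{MV}.

In this paper we determine, for connected spaces, exactly what these two ingredients contribute. It is only a birational homotopy type.

Fix an infinite perfect field $k$. Let $\Sm$ be the category of smooth separated $k$-schemes of finite type, and let $\Op \subset \Sm$ be the full subcategory of open subschemes of affine spaces. Let $H_{\bullet}(k)$ be the $\infty$-category of pointed motivic spaces, that is, of pointed $\Aff^{1}$-invariant Nisnevich sheaves of spaces on $\Sm$. Let $H_{\bullet}^{\Op}(k)$ be the $\infty$-category of pointed $\Aff^{1}$-invariant \emph{Zariski} sheaves of spaces on $\Op$. Restriction $R$ has a left adjoint:
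\[
L \colon H_{\bullet}^{\Op}(k) \rightleftarrows H_{\bullet}(k) \colon R.
\]
A sheaf is \emph{connected} if its stalks are. Our main result is as follows.

\begin{thm}
\label{T:main}
For every connected $F$ in $H_{\bullet}^{\Op}(k)$ the unit $F \to RLF$ is an equivalence. Thus $L$ is fully faithful on connected objects.
\end{thm}

We prove more precisely that the Zariski $\Aff^{1}$-localization of the left Kan extension of $F$ to $\Sm$ already satisfies Nisnevich descent. No transfers, group structure or stabilization are assumed, and the fundamental group may be nonabelian. The connectivity hypothesis cannot be removed (Example \ref{X:sharp}).

Call a motivic space \emph{birational} if it sends dense open immersions to equivalences. Write $\Lb$ for the localization onto the birational spaces.

\begin{thm}
\label{T:image}
Let $\XX$ be a pointed connected motivic space.
\begin{enumerate}
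\item The fiber of the counit $LR\XX \to \XX$ is birational.
\item The counit is an equivalence if and only if $\Lb\XX$ is a constant sheaf.
\end{enumerate}
This condition holds for every $\Aff^{1}$-connected smooth variety, for every quotient $X/U$ with $U \subset X$ dense and open, and for every $T$-suspension.
\end{thm}

For instance the motivic mapping space between two pointed $\Aff^{1}$-connected smooth varieties can be computed in $H_{\bullet}^{\Op}(k)$. The same goes for Thom spaces of positive rank over arbitrary smooth varieties, and for the infinite quaternionic Grassmannian of \cite{PW}. For spectra the connectivity hypothesis disappears.

\begin{thm}
\label{T:S1}
The $\infty$-category of $\Aff^{1}$-invariant Zariski sheaves of spectra on $\Op$ embeds fully faithfully in $SH^{S^{1}}(k)$. In particular every such sheaf is the restriction of an $\Aff^{1}$-invariant Nisnevich sheaf of spectra on $\Sm$.
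\end{thm}

Finally, the affine sphere $HP^{1}$ allows one to drop $\Aff^{1}$-invariance as well.

\begin{cor}
\label{C:HP1}
Formally inverting $HP^{1}$ in the symmetric monoidal $\infty$-category of all Zariski sheaves of spectra on $\Op$ gives $SH(k)$.
\end{cor}

Several comparisons of the two topologies are known. They have the same cohomology for homotopy invariant sheaves with transfers (Voevodsky \cite{V}), and for sheaves already known to be strictly $\Aff^{1}$-invariant in the Nisnevich topology (Morel \cite{M}). The closest unstable results are the affine representability theorems of Morel \cite{M} and of Asok, Hoyois and Wendt \cite{AHW1,AHW2}. These treat isotropic reductive groups, their classifying spaces and certain homogeneous spaces, and they rest on the homotopy invariance of torsors. Birational localizations of motivic spaces are studied in \cite{Mai}. The universal property of $SH$ in terms of all smooth schemes is due to Robalo \cite{R}; see also \cite{DG}. The preprint \cite{Low} recovers $\Aff^{1}$-invariance from the invertibility of $T$ in the setting of non-$\Aff^{1}$-invariant motivic spectra.

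Here is the plan of the proof. Connected objects of $H^{\Op}_{\bullet}(k)$ are built from circles and from the cells $\Aff^{n}/(\Aff^{n}-Z)$. In \S\ref{S:cells} we replace a cell by a smooth affine variety. It is not homogeneous in general, so we use sprays in the sense of Gromov \cite{G} in place of a group action. In \S\ref{S:sprays} they give a natural way of filling horns in the singular complex. In \S\ref{S:homotopies} we show that every $\Aff^{1}$-homotopy over a smooth affine base comes from a spray defined over $k$. Homotopies can therefore be approximated, and this gives Nisnevich excision for a cell in \S\ref{S:excision}. The dilation and local-global arguments follow Quillen \cite{Q} and Vaserstein \cite[Chapter IV]{Lam}, and the descent to affine space follows Lindel \cite{Li} and Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. For related constructions of sprays from local parametrizations see Banecki \cite{Ba}.

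To pass from cells to their colimits we need to control quotients of nonabelian fundamental groups (\S\ref{S:quotients}). Theorem \ref{T:main} is proved in \S\ref{S:colimits}, Theorem \ref{T:image} in \S\ref{S:birational}, and the stable statements in \S\ref{S:spectra}. The proofs use Gabber's lemma and Morel's theorems, and we make no claim over more general bases.

\section{Two motivic localizations}
\label{S:prelim}

Presheaves take values in the $\infty$-category of spaces, and limits and colimits are homotopy limits and colimits. We extend presheaves on $\Sm$ to essentially smooth schemes by taking colimits. A \emph{local ring} $\OO$ always means a local ring of an essentially smooth scheme. Since our schemes are noetherian of finite dimension, in both topologies descent is equivalent to excision, Postnikov towers converge, and equivalences are detected on stalks.

We write $\LZ$ and $\LN$ for the localizations onto the $\Aff^{1}$-invariant Zariski sheaves and onto the motivic spaces. We write $T = \Aff^{1}/\GG_{m}$ and $\Sing X(A) = X(A[\Delta^{\bullet}])$.

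Let $\iota$ be left Kan extension from $\Op$ to $\Sm$. It is fully faithful and preserves the point. The category $\Op$ is closed under open subschemes and products. So restriction to $\Op$ preserves $\LZ$-local objects and $\LZ$-equivalences, and for $F$ in $H^{\Op}_{\bullet}(k)$ we have
\begin{equation}
\label{E:unit}
(\LZ\iota F)|_{\Op} \simeq F, \qquad\qquad LF \simeq \LN(\LZ\iota F).
\end{equation}

A Nisnevich sheaf of groups $G$ is \emph{strongly invariant} if $BG$ is a motivic space. An abelian one $M$ is \emph{strictly invariant} if all the $K(M,n)$ are motivic spaces. The functor $\LN$ preserves connected objects \cite[\S2, Corollary 3.22]{MV}. We use three further results.

\begin{thm}[Morel {\cite[Chapters 5 and 6]{M}}]
\label{T:Morel}
For a pointed motivic space the sheaf $\pi_{1}$ is strongly invariant, and $\pi_{n}$ is strictly invariant for $n \geq 2$. A strongly invariant abelian sheaf is strictly invariant. Strictly invariant sheaves are closed under kernels, cokernels and extensions of Nisnevich sheaves, and their Zariski and Nisnevich cohomology groups agree on $\Sm$.
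\end{thm}

\begin{thm}[Gabber {\cite[Theorem 3.1.1]{CTHK}}]
\label{T:Gabber}
Let $Y$ be smooth and connected of dimension $d \geq 1$, and let $Z \subsetneq Y$ be closed and reduced. Every point of $Y$ has a neighborhood $U$ with an \'etale map $\varphi \colon U \to \Aff^{1}_{V}$, where $V \subset \Aff^{d-1}$ is open, such that $Z \cap U$ is finite over $V$, the restriction of $\varphi$ to $Z \cap U$ is a closed immersion, and $\varphi^{-1}\varphi(Z \cap U) = Z \cap U$.
\end{thm}

\begin{thm}[{\cite[Theorem 3.3.4]{AHW1}, \cite[Proposition 2.1.3]{AHW2}}]
\label{T:AHW}
Let $X$ be a $k$-scheme. Suppose that for every \'etale map $A \to B$ of smooth $k$-algebras and every $f \in A$ with $A/f \cong B/f$ the square formed by the values of $\Sing X$ on $A$, $B$, $A_{f}$ and $B_{f}$ is homotopy cartesian. Then $\Sing X \to \LN X$ is an equivalence on all smooth affine schemes.
\end{thm}

The following consequence of Gabber's theorem is standard.

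\begin{lem}
\label{L:generic}
Let $F$ be a pointed motivic space and $\OO$ a local ring with fraction field $K$. A class in $\pi_{0}F(\OO)$ which is trivial over $K$ is trivial. In particular, torsors over $\OO$ under a strongly invariant sheaf $G$ are trivial, so $BG$ is also the Zariski classifying space of $G$.
\end{lem}

\begin{proof}
The class is defined on a smooth connected $Y$ and is trivial outside some $Z \subsetneq Y$. After shrinking $Y$ to the $U$ of Theorem \ref{T:Gabber}, it factors through
\[
Y \to \Aff^{1}_{V} \to \PP^{1}_{V} \to \PP^{1}_{V}/(\PP^{1}_{V}-Z) \simeq Y/(Y-Z).
\]
The inclusion $\Aff^{1}_{V} \to \PP^{1}_{V}$ is $\Aff^{1}$-homotopic to the map onto the section at infinity, and that section misses $Z$.
\end{proof}

\section{Affine models for the cells}
\label{S:cells}

Let $Z \subsetneq \Aff^{n}$ be the zero locus of $f = (f_{1},\dots,f_{r})$, and set $C(Z) = \Aff^{n}/(\Aff^{n}-Z)$. We call $C(Z)$ a \emph{cell} if $0 \notin Z$. No condition is imposed on the codimension or the singularities of $Z$.

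\begin{lem}
\label{L:wedge}
Up to $\LZ$-equivalence a finite wedge of cells is a retract of a cell.
\end{lem}

\begin{proof}
It suffices to treat two cells $C(Z)$ and $C(Z')$, with $Z' \subset \Aff^{n'}$. On $\Aff^{N} = \Aff^{n} \times (\Aff^{n'})^{r}$ consider the maps $p(z,w) = z$ and $\psi(z,w) = \sum f_{i}(z)w_{i}$. Both have sections, because some $f_{i}(0)$ is nonzero. Hence $C(Z)$ is a retract of $C(p^{-1}Z)$, and $C(Z')$ is a retract of $C(\psi^{-1}Z')$. The two preimages miss the origin. They are disjoint since $\psi$ vanishes on $p^{-1}Z$. By Zariski descent $C(p^{-1}Z) \vee C(\psi^{-1}Z') \simeq C(p^{-1}Z \cup \psi^{-1}Z')$.
\end{proof}

Let $D$ be the nonseparated scheme obtained by gluing two copies of $\Aff^{n}$ along $\Aff^{n}-Z$. Collapsing the first copy gives an $\LZ$-equivalence between $D$ and $C(Z)$. An $A$-point of $D$ is a pair consisting of $z \in A^{n}$ and an idempotent $\epsilon$ of $A/(f(z))$. Let
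\begin{equation}
\label{E:J}
J = \{ (z,y,e) \in \Aff^{n} \times \Aff^{r} \times \Aff^{1} \mid y \cdot f(z) = e(1-e) \}.
\end{equation}
Reducing $e$ modulo $f(z)$ defines a morphism $J \to D$. For $Z = \{0\}$ the scheme $J$ is the quadric $Q_{2n}$ of Asok, Doran and Fasel \cite{ADF}.

\begin{lem}
\label{L:model}
For every $k$-algebra $A$ the map $\Sing J(A) \to \Sing D(A)$ is a trivial Kan fibration. Hence $\LZ J \simeq \LZ C(Z)$.
\end{lem}

\begin{proof}
Let $B = A[\Delta^{p}]$, and let $\mathfrak d \subset B$ be the ideal of the boundary. We are given $(z,\epsilon) \in D(B)$ and a lifting $(\bar y,\bar e)$ modulo $\mathfrak d$. Put $I = (f(z)) \subset B$. Choose $y$ lifting $\bar y$, and choose $e$ lifting both $\bar e$ and $\epsilon$. Then $c = y \cdot f - e(1-e)$ lies in $I \cap \mathfrak d$. For $e' = e + (1-2e)c$ we have
\[
y \cdot f - e'(1-e') = 4e(1-e)c + (1-2e)^{2}c^{2} \in \mathfrak d I.
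\]
So after changing $y$ by an element of $\mathfrak d^{\oplus r}$ the point $(z,y,e')$ is the required lifting.
\end{proof}

From now until the end of \S\ref{S:excision} we write $X = J$. Put $b_{1} = 1-e$ and $b_{2} = e$. Define $\Phi_{1} \colon \Aff^{n+r} \to X$ and $\sigma_{1} \colon X_{b_{1}} \to \Aff^{n+r}$ by
\[
\Phi_{1}(z,a) = \bigl(z,\ (1-a \cdot f)\,a,\ a \cdot f\bigr), \qquad \sigma_{1}(z,y,e) = \bigl(z,\ y/(1-e)\bigr).
\]
Define $\Phi_{2}$ and $\sigma_{2}$ by the symmetry $e \mapsto 1-e$. Then
\begin{equation}
\label{E:charts}
b_{1} + b_{2} = 1, \qquad \Phi_{i}\sigma_{i} \text{ is the inclusion } X_{b_{i}} \subset X.
\end{equation}
Each $\sigma_{i}$ is an isomorphism onto the open subscheme $a \cdot f \neq 1$, and the two charts meet. So $X$ is smooth, affine and geometrically integral. These are the only properties of $X$ which we use.

\section{Sprays and the filling of horns}
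\label{S:sprays}

Fix a closed embedding of $X$ in an affine space, so that points of $X$ are vectors. Letters such as $v$ denote finite lists of indeterminates.

\begin{lem}
\label{L:dilation}
Let $b \in A$ be a nonzerodivisor, and let $F \in X(A_{b}[v])$ satisfy $F(0) \in X(A)$. Then $F(b^{N}v) \in X(A[v])$ for large $N$.
\end{lem}

\begin{proof}
The substitution clears the denominators of all nonconstant terms. The equations of $X$ continue to hold because $A \subset A_{b}$.
\end{proof}

\begin{defn}
A \emph{spray} is a $k$-morphism $s \colon X \times \Aff^{m} \to X$ with $s(x,0) = x$. For $x,y \in X(A)$ we write $x \rightsquigarrow y$ if $y = s(x,\xi)$ for some spray $s$ and some $\xi \in A^{m}$.
\end{defn}

The relation $\rightsquigarrow$ is preserved by maps of $k$-algebras. It is transitive because $s'(s(x,v),v')$ is again a spray.

\begin{lem}
\label{L:diagonal}
There exist a spray $s$, a function $Q$ on $X \times X$ equal to $1$ on the diagonal, and a morphism $\xi \colon (X \times X)_{Q} \to \Aff^{m}$ vanishing on the diagonal, such that $s(y,\xi(x,y)) = x$.
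\end{lem}

\begin{proof}
By \eqref{E:charts} and Lemma \ref{L:dilation}, $s_{i}(y,v) = \Phi_{i}(\sigma_{i}(y) + b_{i}(y)^{d}v)$ is a spray for large $d$. Where $b_{i}(x)b_{i}(y)$ is invertible we have $s_{i}(y,\xi_{i}(x,y)) = x$ with
\[
\xi_{i}(x,y) = \frac{\sigma_{i}(x)-\sigma_{i}(y)}{b_{i}(y)^{d}} = \frac{\nu_{i}(x,y)}{(b_{i}(x)b_{i}(y))^{l}}.
\]
Here $l \geq 1$, and $\nu_{i}$ is regular on $X \times X$ and vanishes on the diagonal.

Let $\Lambda$ be the domain obtained from $k[X \times X]$ by inverting the functions equal to $1$ on the diagonal. The ideal $I \subset \Lambda$ of the diagonal lies in the Jacobson radical. Let $x,y \in X(\Lambda)$ be the two projections. The elements $\beta = b_{1}(x)b_{1}(y)$ and $b = b_{2}(x)$ are comaximal modulo $I$, hence comaximal. Choose $\lambda \in \beta^{2l}\Lambda$ with $1-\lambda \in b^{2l}\Lambda$. Then $\xi' = \lambda\,\xi_{1}(x,y)$ has entries in $I$. Put $y' = s_{1}(y,\xi') \in X(\Lambda)$.

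We claim that $y' \equiv x$ modulo $b^{2l}I$. This can be checked in $\Lambda_{b}$ and in $\Lambda_{\beta}$. In $\Lambda_{b}$ it follows from $y' \equiv y \equiv x$ modulo $I$. In $\Lambda_{\beta}$ it follows from $x = s_{1}(y,\xi_{1})$ and $\xi' - \xi_{1} = (\lambda-1)\xi_{1}$.

Therefore $b_{2}(y')$ is a unit times $b$, and $\nu_{2}(x,y')$ has entries in $b^{2l}I$. So $\xi'' = \xi_{2}(x,y')$ has entries in $I$. The equality $s_{2}(y',\xi'') = x$ holds over $\Lambda_{b}$, hence over $\Lambda$. Take for $s$ the composite spray, for $\xi$ the pair $(\xi',\xi'')$, and for $Q$ a common denominator.
\end{proof}

The next operation moves the starting point of a homotopy. For a group it would be $z\,h(0)^{-1}h(t)$.

\begin{prop}
\label{P:connection}
There are maps $\tau \colon X(A) \times X(A[t]) \to X(A[t])$, natural in the $k$-algebra $A$, such that
\[
\tau(z,h)(0) = z, \qquad\qquad \tau(h(0),h) = h.
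\]
\end{prop}

\begin{proof}
The morphism $M(x,y,y') = s(y',\xi(x,y))$ is defined where $Q(x,y)$ is invertible, and $M(x,y,y) = x$. So for some $N$ and some vectors $c_{j}$ of regular functions on $X^{3}$ we have
\[
M(x,y,y') = x + Q(x,y)^{-N}\sum_{j} c_{j}(x,y,y')\,(y'_{j}-y_{j}).
\]
Given $z$ and $h$, write $h(t) = h(0) + t\,g(t)$ and $q = Q(z,h(0))$, and set
\[
\tau(z,h) = z + t \sum_{j} c_{j}\bigl(z,h(0),h(q^{N}t)\bigr)\, g_{j}(q^{N}t).
\]
This vector is natural in $A$. After inverting $q$ it equals $M(z,h(0),h(q^{N}t))$.

To see that it lies in $X$, we may assume by naturality that $h$ is defined over a finitely generated algebra $A_{0}$, that $A = k[X] \otimes A_{0}$, and that $z$ is the universal point. The fibers of the flat map $\Spec A \to \Spec A_{0}$ are integral. On each of them $q$ is nonzero, since it is $1$ at $h(0)$. So $q$ is a nonzerodivisor, and the equations of $X$ may be checked after inverting it.

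The first identity is clear. If $z = h(0)$, then $q = 1$ and $\xi(z,h(0)) = 0$, which gives the second.
\end{proof}

\begin{cor}
\label{C:horns}
To a simplex $F \in \Sing X(A)_{p}$ and a horn $G \colon \Lambda^{p}_{i} \to \Sing X(A)$ one can assign, naturally in $A$, a simplex $c(F,G)$ extending $G$, in such a way that $c(F,G) = F$ whenever $F$ extends $G$. In particular $\Sing X(A)$ is a Kan complex.
\end{cor}

\begin{proof}
Let $t_{1},\dots,t_{p}$ be the barycentric coordinates which vanish at the vertex $i$. The horn consists of compatible maps $G_{j}$ on the hyperplanes $t_{j} = 0$. Put $F_{0} = F$ and $F_{j} = \tau(G_{j},F_{j-1})$, where $t_{j}$ plays the role of $t$ and the other variables are placed in the base ring. Then $F_{j}$ restricts to $G_{j}$.

Suppose that $l < j$ and that $F_{j-1}$ restricts to $G_{l}$. On the hyperplane $t_{l} = 0$ the starting point of $F_{j-1}$ is already $G_{j}$, so $F_{j}$ also restricts to $G_{l}$. Hence $c(F,G) = F_{p}$ has the required properties.
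\end{proof}

\section{Homotopies over a smooth base}
\label{S:homotopies}

\begin{thm}
\label{T:tame}
If $A$ is a smooth $k$-algebra and $h \in X(A[t])$, then $h(0) \rightsquigarrow h(1)$.
\end{thm}

For any $k$-algebra $A$ call $h \in X(A[t])$ \emph{tame} if $h(a) \rightsquigarrow h(a+t)$ in $X(A[a,t])$. We will show that every $h$ over a smooth domain is tame.

\begin{lem}
\label{L:rational}
Let $P$ be a localization of a polynomial ring $k[p]$, and let $P \to A$ be a map of $k$-algebras. If $\Psi \in X(P[v])$ and $\eta$ is a vector over $A[t]$, then $h = \Psi(\eta)$ is tame.
\end{lem}

\begin{proof}
We may assume that $P = k[p]_{b}$. Let $x$ be the universal point of $X$. Consider
\[
\sigma(x,p,v,v',t) = \tau\bigl(x,\Psi(v+tv')\bigr) \in X\bigl(k[X][p,v,v']_{b}[t]\bigr).
\]
It equals $x$ for $t = 0$. By Lemma \ref{L:dilation}, $\sigma(x,p,v,v',b^{N}t)$ is a spray with parameters $(p,v,v',t)$. Substituting $x = \Psi(v)$ and $t = b^{-N}$ gives $\Psi(v) \rightsquigarrow \Psi(v+v')$. Now put $v = \eta(a)$ and $v' = \eta(a+t)-\eta(a)$.
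\end{proof}

\begin{lem}
\label{L:local}
Let $A$ be a domain. If $h \in X(A[t])$ is tame over $A_{\mathfrak m}$ for every maximal ideal $\mathfrak m$, then it is tame.
\end{lem}

\begin{proof}
The set $I$ of $b \in A$ with $h(a) \rightsquigarrow h(a+bt)$ is an ideal, by substitution and transitivity. Given $\mathfrak m$, there are $b \notin \mathfrak m$, a spray $s$ and vectors $c_{j}$ over $A[a]$ such that
\[
h(a+t) = s\Bigl(h(a),\ b^{-l}\sum c_{j}t^{j}\Bigr).
\]
With indeterminates $\beta$ and $C_{j}$ in place of $b$ and $c_{j}$, put
\[
\sigma(x,C,\beta,t) = \tau\Bigl(x,\ s\bigl(x,\ \beta^{-l}\textstyle\sum C_{j}t^{j}\bigr)\Bigr).
\]
It equals $x$ for $t = 0$, so $\sigma(x,C,\beta,\beta^{N}t)$ is a spray for large $N$. Its value at $(h(a),c,b,t)$ is $h(a+b^{N}t)$, as one checks over $A_{b}$. Thus $b^{N} \in I$, and $I$ lies in no maximal ideal.
\end{proof}

\begin{lem}
\label{L:patch}
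Let $S \to S'$ be a map of $k$-algebras. Let $\gamma \in S$ be a nonzerodivisor in both rings, with $S/\gamma \cong S'/\gamma$. Suppose that $y \in X(S')$ can be written as $\Phi(\xi)$ with $\Phi \in X(k[v])$ and $\xi$ a vector over $S'_{\gamma}$. Then $y = \Psi(\eta)$ with $\Psi \in X(S[v])$ and $\eta$ a vector over $S'$.
\end{lem}

\begin{proof}
The hypotheses give $S/\gamma^{N} \cong S'/\gamma^{N}$ for all $N$. Hence
\begin{equation}
\label{E:approx}
S'_{\gamma} = S_{\gamma} + \gamma^{N}S', \qquad\qquad S = S_{\gamma} \times_{S'_{\gamma}} S'.
\end{equation}
Choose $N$ with $\Phi(\xi+\gamma^{N}v) \in X(S'[v])$. Write $\xi = \xi' + \gamma^{N}\eta$ with $\xi'$ over $S_{\gamma}$ and $\eta$ over $S'$. Then $\Psi = \Phi(\xi'+\gamma^{N}v)$ is defined over $S_{\gamma}$. It equals $\Phi(\xi+\gamma^{N}(v-\eta))$, so it is also defined over $S'$. Hence it is defined over $S$.
\end{proof}

The essential case is that of a field. There we rescale the homotopy so that the Galois conjugates of its polar locus become disjoint.

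\begin{lem}
\label{L:field}
Let $K/k$ be a finitely generated field extension and $h \in X(K[t])$. Then $h = \Phi(\xi)$ with $\Phi \in X(k[v])$ and $\xi$ a vector over $K[t]$.
\end{lem}

\begin{proof}
Write $K = F(\theta)$ with $F/k$ purely transcendental and $\theta$ separable over $F$. Let $\pi(u)$ be the minimal polynomial of $\theta$, and let $E$ be a Galois closure of $K/F$. By \eqref{E:charts} there are an $i$ and a polynomial $p \in K[t]$ with $p(0) = 1$ such that $h$ factors through $\Phi_{i}$ over $K[t]_{p}$. Put
\[
P = F[u]_{(\pi)}, \qquad \ell(u) = \frac{\pi(u)}{(u-\theta)\,\pi'(\theta)}, \qquad q = p(\ell(u)t) \in K[u,t].
\]
For $F$-embeddings $\alpha,\beta \colon K \to E$, the value $\ell^{\alpha}(\theta^{\beta})$ is $1$ if $\alpha = \beta$ and $0$ otherwise.

We claim that for $\alpha \neq \beta$ the elements $q^{\alpha}$ and $q^{\beta}$ are comaximal in $(P \otimes_{F} E)[t]$. A prime ideal of this ring lies over either $0$ or an ideal $(u-\theta^{\rho})$ of $E[u]$. In the second case one of the two elements reduces to $p(0) = 1$. In the first case suppose that both vanish. Then $\ell^{\alpha}t$ and $\ell^{\beta}t$ are nonzero and algebraic over $E$ in the residue field. But their ratio is a constant multiple of $(u-\theta^{\beta})/(u-\theta^{\alpha})$, which is transcendental. This proves the claim.

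Let $\gamma = \prod_{\alpha} q^{\alpha} \in F[u,t]$ and $q' = \gamma/q$. Consider the domains
\[
S = P[t], \qquad\qquad S' = (P \otimes_{F} K)[t]_{q'}.
\]
By the claim $S'/\gamma = (P \otimes_{F} K)[t]/q$. The map $S/\gamma \to S'/\gamma$ is bijective, because after tensoring with $E$ it is the isomorphism of the Chinese remainder theorem. The point $h(\ell t) \in X(S')$ factors through $\Phi_{i}$ over $S'_{\gamma}$. So Lemma \ref{L:patch} gives $h(\ell t) = \Psi(t,\eta)$ with $\Psi \in X(P[t,v])$ and $\eta$ over $S'$.

The substitution $u \mapsto \theta$ sends $\ell$ and $q'$ to $1$. It therefore defines a map $S' \to K[t]$ which sends $h(\ell t)$ to $h$. Thus $h$ is tame by Lemma \ref{L:rational}, and in particular $h(0) \rightsquigarrow h(t)$. Since $h(0)$ factors through $\Phi_{i}$, the lemma follows with $\Phi(v,v') = s(\Phi_{i}(v),v')$ for a suitable spray $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tame}]
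We can treat the factors of $A$ one after another, so assume that $A$ is a domain. By Lemma \ref{L:local} it suffices to show that $h$ is tame over $\OO = A_{\mathfrak m}$. By Lemma \ref{L:field} we have $h = \Phi(\xi)$ over $\OO_{g}[t]$ for some nonzero $g$. If $g$ is a unit we conclude by Lemma \ref{L:rational}.

Otherwise apply Theorem \ref{T:Gabber} to the reduced divisor of $g$. Its image in $\Aff^{1}_{V}$ is a divisor. We obtain a local ring $P$ of an affine space, a map $P \to \OO$, and an element $\gamma \in P$ with $P/\gamma \cong \OO/\gamma$ and $\OO_{\gamma} = \OO_{g}$. Lemma \ref{L:patch} for $P[t] \to \OO[t]$ and Lemma \ref{L:rational} show that $h$ is tame.
\end{proof}

\section{Nisnevich excision for the cells}
\label{S:excision}

\begin{prop}
\label{P:family}
Let $A \to A'$ be a map of $k$-algebras with $A'$ smooth. Let $K$ be a simplicial set obtained from $K_{0}$ by filling finitely many horns. Let $\phi_{0} \colon K_{0} \to \Sing X(A)$ and $\phi \colon K \to \Sing X(A')$ be compatible maps. Then there are a map $\Psi \colon K \to \Sing X(A[v])$ extending $\phi_{0}$ and a vector $w$ over $A'$ such that $\Psi(w) = \phi$.
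\end{prop}

\begin{proof}
We treat one horn at a time. So we have a horn $G$ over $A[v]$ and a simplex $\sigma$ over $A'$ extending $G(w)$. Use the coordinates $t_{1},\dots,t_{p}$ of Corollary \ref{C:horns}, and let $x \in X(A[v])$ be the value of $G$ at their origin.

Theorem \ref{T:tame}, applied to the homotopy $\sigma(tt_{1},\dots,tt_{p})$, gives $\sigma = s(x(w),\xi)$ with $\xi$ a vector over $A'[t_{1},\dots,t_{p}]$. Replace the list $w'$ of coefficients of $\xi$ by new indeterminates $v'$. The formula $s(x,\xi)$ then defines a simplex $F$ over $A[v,v']$ with $F(w,w') = \sigma$. The simplex $c(F,G)$ extends $G$, and by naturality it specializes to $c(\sigma,G(w)) = \sigma$.
\end{proof}

\begin{thm}
\label{T:cells}
For every cell, $\LZ C(Z)$ is a connected motivic space.
\end{thm}

\begin{proof}
We verify the hypothesis of Theorem \ref{T:AHW} for $X = J$. Write $\mathsf S = \Sing X$. We may assume that $A$ is a domain, that $f \neq 0$ and that $B \neq 0$. Then the four maps of rings are injective, and \eqref{E:approx} gives $\mathsf S(A) = \mathsf S(A_{f}) \cap \mathsf S(B)$. All four simplicial sets are Kan complexes.

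The homotopy pullback is the complex $\mathsf P$ of paths in $\mathsf S(B_{f})$ which start in $\mathsf S(A_{f})$ and end in $\mathsf S(B)$. Let $\mathsf P' \subset \mathsf P$ consist of the paths lying in $\mathsf S(A_{f})$. These end in $\mathsf S(A)$, so the inclusion $\mathsf S(A) \to \mathsf P'$ of the constant paths is an equivalence. It suffices to deform every $\phi \colon (\Delta^{p},\partial\Delta^{p}) \to (\mathsf P,\mathsf P')$ into $\mathsf P'$, keeping the boundary fixed.

Regard $\phi$ as a map from $K = \Delta^{p} \times \Delta^{1}$ to $\mathsf S(B_{f})$. It sends
\[
K_{0} = (\Delta^{p} \times 0) \cup (\partial\Delta^{p} \times \Delta^{1})
\]
into $\mathsf S(A_{f})$. Proposition \ref{P:family} gives a map $\Psi \colon K \to \mathsf S(A_{f}[v])$, independent of $v$ on $K_{0}$, and a vector $w$ over $B_{f}$ with $\Psi(w) = \phi$.

By Lemma \ref{L:dilation} there is an $N$ such that the restriction of $\Psi(w+f^{N}v)$ to $\Delta^{p} \times 1$ is defined over $B[v]$. By \eqref{E:approx} there is a vector $\eta$ over $B$ such that $w + f^{N}\eta$ is defined over $A_{f}$. Consider
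\[
\Psi(w + \mu f^{N}\eta) \colon K \to \mathsf S(B_{f}[\mu]).
\]
For any algebra $C$ there is a natural map $\mathsf S(C[\mu]) \times \Delta^{1} \to \mathsf S(C)$. On a simplex $\alpha \colon [q] \to [1]$ of $\Delta^{1}$ it substitutes $\mu = \sum_{\alpha(j)=1}t_{j}$. It turns our family into a simplicial homotopy starting at $\phi$. This homotopy is constant on $K_{0}$, keeps $\Delta^{p} \times 1$ inside $\mathsf S(B)$, and ends inside $\mathsf S(A_{f})$. It is the required deformation.

So $\Sing J \to \LN J$ is a Zariski local equivalence, and $\LZ J \simeq \LN J$. By Lemma \ref{L:model}, $\LZ C(Z)$ is a motivic space. It is connected since $C(Z)$ is equivalent to the suspension of the pointed scheme $\Aff^{n}-Z$.
\end{proof}

\section{Quotients of strongly invariant sheaves}
\label{S:quotients}

The following statement goes back to Choudhury and Hogadi \cite{CH}. Images and quotients of strongly invariant sheaves are also the subject of the recent preprints \cite{Hur1,Hur2}. We give a direct proof, modeled on the proof of the Bass-Quillen conjecture for smooth algebras.

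\begin{prop}
\label{P:quotient}
Let $1 \to N \to G \to Q \to 1$ be an exact sequence of Nisnevich sheaves of groups, with $G$ strongly invariant and $Q$ $\Aff^{1}$-invariant. Then $N$ and $Q$ are strongly invariant, and $G(\OO) \to Q(\OO)$ is onto for every local ring $\OO$.
\end{prop}

\begin{proof}
A subsheaf of an $\Aff^{1}$-invariant sheaf is $\Aff^{1}$-invariant, so $N$ is. For an $\Aff^{1}$-invariant sheaf of groups, pullback of torsors from $V$ to $\Aff^{1}_{V}$ is fully faithful. So the property of being pulled back from $V$ is Nisnevich local on $V$. It holds if and only if the torsor is trivial on $\Aff^{1}_{\OO}$ for all the henselizations $\OO$ of $V$.

Let $\OO$ be henselian. An $N$-torsor on $\Aff^{1}_{\OO}$ becomes trivial as a $G$-torsor. So it is the boundary of an element of $Q(\Aff^{1}_{\OO}) = Q(\OO)$. That element lifts to $G(\OO)$, so the torsor is trivial. Thus $N$ is strongly invariant. The surjectivity on all local rings now follows from Lemma \ref{L:generic}. We treat $Q$ in two steps.

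\emph{Step 1. A $Q$-torsor on $\Aff^{1}_{V}$ which is trivial outside a closed subscheme $Z$ finite over $V$ is pulled back from $V$.}

We may assume that $V = \Spec\OO$ is henselian, and we must show that the torsor is trivial. For each closed point $z$ of $Z$ let $W_{z}$ be the henselization of $\Aff^{1}_{\OO}$ at $z$. The torsor is glued from trivial ones by elements $q_{z} \in Q(W_{z}-Z)$.

The generic point of the closed fiber of $W_{z} \to V$ is not in $Z$, and $q_{z}$ lifts to $G$ over the local ring of that point. So $q_{z}$ lifts on $W_{z} - Z_{z}$ for some closed subscheme $Z_{z} \supset Z \cap W_{z}$ which meets the closed fiber only in $z$. Since $\OO$ is henselian, $Z_{z}$ is finite over $V$. By Nakayama's lemma it embeds in $\Aff^{1}_{\OO}$ as a closed subscheme. Being henselian, it is its own preimage in $W_{z}$.

Replace $Z$ by the disjoint union of the $Z_{z}$. The lifted elements glue trivial $G$-torsors to a $G$-torsor on $\Aff^{1}_{\OO}$ which induces the given torsor. That $G$-torsor is trivial.

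\emph{Step 2. For $Y$ smooth and connected, every $Q$-torsor $P$ on $Y \times \Aff^{1}$ is pulled back from $Y$.}

We use induction on $\dim Y$. Nisnevich torsors are generically trivial, so by Step 1 the torsor $P$ is trivial on $\Aff^{1}_{k(Y)}$. This settles dimension $0$. In general $P$ is trivial on $(Y-Z) \times \Aff^{1}$ for some $Z \subsetneq Y$.

The question is local, so we may assume that we have $\varphi \colon Y \to \Aff^{1}_{V}$ as in Theorem \ref{T:Gabber}. Gluing $P$ to the trivial torsor gives a torsor on $\Aff^{1}_{V} \times \Aff^{1}$ which pulls back to $P$. It is trivial outside $\varphi(Z) \times \Aff^{1}$, which is finite over $V \times \Aff^{1}$. By Step 1 it is pulled back from $V \times \Aff^{1}$, and then by induction it is pulled back from $V$.
\end{proof}

\begin{cor}
\label{C:Moore}
\textup{(a)} Strictly invariant sheaves are closed under kernels, cokernels and extensions in the category of abelian Zariski sheaves on $\Sm$.

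\textup{(b)} If $G_{\bullet}$ is a simplicial strongly invariant sheaf of groups, then its homotopy sheaves $\pi_{p}(G_{\bullet})$, formed in the Zariski topology, are strongly invariant.
\end{cor}

\begin{proof}
(a) A short exact sequence of strictly invariant Nisnevich sheaves is exact on local rings. With Theorem \ref{T:Morel} this gives the claim for kernels and cokernels. For an extension of Zariski sheaves, compare it with its Nisnevich sheafification and use the five lemma.

(b) The image of a map of strongly invariant sheaves is $\Aff^{1}$-invariant. So by Proposition \ref{P:quotient} the kernel and the image are strongly invariant. Hence so are the terms $N_{p}$, the cycles $Z_{p}$ and the boundaries $B_{p}$ of the Moore complex of $G_{\bullet}$ in Nisnevich sheaves. The quotient $Z_{p}/B_{p}$ is the fiber of $B(B_{p}) \to B(Z_{p})$. So it is $\Aff^{1}$-invariant, and therefore strongly invariant. Finally $N_{p+1} \to B_{p}$ and $Z_{p} \to Z_{p}/B_{p}$ are onto on local rings, so the Zariski homotopy sheaves are the same.
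\end{proof}

\section{Colimits of connected motivic spaces}
\label{S:colimits}

\begin{lem}
\label{L:fibration}
Let $F \to E \to BG$ be a fiber sequence of Zariski sheaves on $\Sm$. If $G$ is strongly invariant and $F$ is a motivic space, then $E$ is a motivic space.
\end{lem}

\begin{proof}
Since $BG$ is $\Aff^{1}$-invariant and satisfies Nisnevich excision, it suffices to check these properties for the fiber $E_{x}$ over each $x \in BG(Y)$, as a presheaf on schemes over $Y$. They are Zariski local on $Y$. By Lemma \ref{L:generic} the torsor $x$ is Zariski locally trivial, so $E_{x}$ is locally equivalent to $F$.
\end{proof}

\begin{lem}
\label{L:sheaves}
\textup{(a)} A pointed connected motivic space is connected in the Zariski topology, and its Zariski and Nisnevich homotopy sheaves agree.

\textup{(b)} Let $Y$ be a pointed connected Zariski sheaf on $\Sm$. Suppose that its Zariski homotopy sheaves are strongly invariant Nisnevich sheaves. Then $Y$ is a motivic space.
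\end{lem}

\begin{proof}
By Theorem \ref{T:Morel} and Lemma \ref{L:generic}, the Eilenberg-Mac Lane objects of strongly invariant sheaves are the same in the two topologies. Evaluating the Nisnevich Postnikov tower on a local ring gives (a). In (b), the Zariski Postnikov tower of the universal cover of $Y$ consists of principal fibrations classified by maps to motivic spaces. So the universal cover is a motivic space. Now apply Lemma \ref{L:fibration}.
\end{proof}

Let $\mathcal G$ be the class of pointed connected motivic spaces, regarded inside the $\infty$-category of pointed $\Aff^{1}$-invariant Zariski sheaves on $\Sm$.

\begin{prop}
\label{P:sifted}
The class $\mathcal G$ is closed under retracts, filtered colimits and geometric realizations.
\end{prop}

\begin{proof}
Excision, $\Aff^{1}$-invariance and connectedness are preserved by retracts and by filtered colimits of presheaves. Let $\XX_{\bullet}$ be a simplicial object of $\mathcal G$, and let $Y$ be its realization in Zariski sheaves. It suffices to show that $Y$ is a motivic space.

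Let $\XX'_{p}(U) \subset \XX_{p}(U)$ be the component of the base point. By Lemma \ref{L:sheaves}(a), $Y$ is the Zariski sheafification of $U \mapsto |\XX'_{\bullet}(U)|$. For a simplicial pointed connected space there is a natural convergent first quadrant spectral sequence $\pi_{p}\pi_{q} \Rightarrow \pi_{p+q}$ \cite[Theorem B.5]{BF}. Sheafifying it gives a spectral sequence of Zariski sheaves
\[
E^{2}_{p,q} = \pi_{p}(\pi_{q}\XX_{\bullet}) \Longrightarrow \pi_{p+q}Y, \qquad p \geq 0,\ q \geq 1.
\]
All its terms are abelian except possibly $E^{2}_{0,1} = \pi_{1}Y$. By Lemma \ref{L:sheaves}(a) and Corollary \ref{C:Moore}(b) the $E^{2}$ terms are strongly invariant. So the abelian ones are strictly invariant. By Corollary \ref{C:Moore}(a) the $\pi_{n}Y$ with $n \geq 2$ are strictly invariant. We conclude by Lemma \ref{L:sheaves}(b).
\end{proof}

\begin{prop}
\label{P:generators}
For $U_{1},\dots,U_{m}$ in $\Op$, the space $\LZ(\Sigma U_{1+} \vee \dots \vee \Sigma U_{m+})$ is in $\mathcal G$.
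\end{prop}

\begin{proof}
Discard the empty $U_{i}$. Since $k$ is infinite, we may translate the others so that they contain the origin. Then $\Sigma U_{i+} \simeq S^{1} \vee \Sigma U_{i}$, and $\Sigma U_{i}$ is $\LZ$-equivalent to a cell. So we must treat $Y = B\Gamma \vee C$, where $\Gamma$ is a free group and $C$ is a finite wedge of cells.

The $\Gamma$-cover $\widetilde Y$ of the presheaf $Y$ is a tree with a copy of $C$ at each vertex. So it is equivalent to a filtered colimit of finite wedges of cells. By Lemma \ref{L:wedge}, Theorem \ref{T:cells} and Proposition \ref{P:sifted}, $\LZ\widetilde Y$ is in $\mathcal G$.

Let $Y'$ be the homotopy quotient of $\LZ\widetilde Y$ by $\Gamma$ in Zariski sheaves. Then $Y \to Y'$ is an $\LZ$-equivalence. Constant sheaves of groups are strongly invariant, so Lemma \ref{L:fibration} applies to $\LZ\widetilde Y \to Y' \to B\Gamma$. Hence $\LZ Y \simeq Y'$ is in $\mathcal G$.
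\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
A pointed connected object of an $\infty$-topos is the realization of its resolution by the iterates of $\Sigma\Omega$. So $F$ lies in the class of pointed Zariski sheaves on $\Op$ generated under colimits by the $\Sigma U_{+}$. Hence $\LZ\iota F$ lies in the class generated under colimits by the $\LZ\Sigma U_{+}$ with $U$ in $\Op$.

That class is generated by the finite wedges of these objects under filtered colimits and geometric realizations. By Propositions \ref{P:sifted} and \ref{P:generators} it is contained in $\mathcal G$. So $\LZ\iota F$ is a connected motivic space, and \eqref{E:unit} gives $RLF \simeq F$.
\end{proof}

\begin{exa}
\label{X:sharp}
The theorem fails without connectivity. Let $k = \RR$, and let $U \subset \Aff^{4}$ be the group of units of Hamilton's quaternions. For $V$ in $\Op$, the norm of a morphism $V \times \Aff^{1} \to U$ is constant along $\Aff^{1}$. The norm is positive definite and the real points of $V$ are dense, so the morphism itself is constant along $\Aff^{1}$. Thus $U$ is already an object of $H^{\Op}_{\bullet}(\RR)$, and in it the points $1$ and $-1$ lie in different components. But they are $R$-equivalent in the group of quaternions of norm one. By Balwe and Sawant \cite{BS} they therefore lie in the same component of $(LU)(\RR)$.
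\end{exa}

\section{The birational part of a motivic space}
\label{S:birational}

\begin{lem}
\label{L:supports}
Let $\XX' \to \XX$ be a map in $H_{\bullet}(k)$ which is an equivalence on $\Op$. For every smooth $Y$ and every dense open $U \subset Y$ the map $\Map_{\bullet}(Y/U,\XX') \to \Map_{\bullet}(Y/U,\XX)$ is an equivalence.
\end{lem}

\begin{proof}
Put $Z = Y-U$. By Zariski descent it suffices to treat $Y'/(Y'-Z)$, where $Y'$ is an open subset of a neighborhood $Y''$ as in Theorem \ref{T:Gabber}. Let $W$ be the complement in $\Aff^{1}_{V}$ of $\varphi(Z \cap (Y''-Y'))$. By Nisnevich excision $Y'/(Y'-Z) \simeq W/(W - \varphi(Z \cap Y'))$. Both schemes on the right are in $\Op$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:image}]
By Lemma \ref{L:sheaves}(a) the sheaf $R\XX$ is connected. So $\XX' = LR\XX$ is connected, and by Theorem \ref{T:main} the counit $\XX' \to \XX$ is an equivalence on $\Op$. Let $F$ be its fiber. In particular $F(k)$ is contractible.

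(1) Let $Y$ be smooth and connected with function field $K$. Taking the colimit over $U$ in Lemma \ref{L:supports}, we see that $\XX'(Y) \to \XX'(K)$ and $\XX(Y) \to \XX(K)$ have the same fiber over the base point. The space $\XX'(K)$ is connected, so the square formed by these two maps is cartesian. Hence $F(Y) \simeq F(K)$, and $F$ is birational.

(2) The functor $\Lb$ preserves colimits and contracts the nonempty objects of $\Op$. Constant sheaves are birational, and among birational spaces they are closed under colimits. So $\Lb\XX'$ is constant, which proves necessity.

Conversely suppose that $\Lb\XX$ is the constant sheaf on a space $\mathsf K$, necessarily connected. In the Nisnevich $\infty$-topos the counit is classified by a map $\XX \to B\Aut(F)$. The sheaf of endomorphisms of $F$ is birational and $\Aff^{1}$-invariant, hence so is its group of units $\Aut(F)$.

A presheaf which inverts dense open immersions and sends disjoint unions to products satisfies Nisnevich excision. So $B\Aut(F)$ can be computed sectionwise on connected schemes, and it is a birational motivic space. The classifying map therefore factors through $\mathsf K$. That is, the counit is pulled back from a map $E \to \mathsf K$ with fiber $F$.

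The space of sections of $E \to \mathsf K$ is a limit over $\mathsf K$ of spaces equivalent to $F(k)$, so it is contractible. Thus the counit has a section, which can be made pointed since $F(k)$ is contractible. So $\XX$ is a retract of $\XX'$. The counit of $\XX'$ is an equivalence by Theorem \ref{T:main}, hence so is that of $\XX$.

It remains to check the examples. A quotient $X/U$ is connected by Lemma \ref{L:generic}, and $\Lb(X/U)$ is a point. A $T$-suspension is a colimit of quotients $(X \times \Aff^{1})/(X \times \GG_{m})$. If $X$ is an $\Aff^{1}$-connected smooth variety, its generic point is homotopic to the base point. So some dense open immersion $U \to X$ is nullhomotopic. It becomes an equivalence under $\Lb$, so $\Lb X$ is a point.
\end{proof}

\begin{cor}
Let $\XX$ and $\YY$ be pointed connected motivic spaces with constant birational localizations, for instance $\Aff^{1}$-connected smooth varieties. A pointed map $\XX \to \YY$ is an equivalence as soon as it is one on the fields $k(t_{1},\dots,t_{n})$ for $n \geq 0$.
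\end{cor}

\begin{proof}
Apply Lemma \ref{L:generic} to the fiber and to its loop spaces. It shows that the fiber is contractible on the local rings of affine spaces. Since $R\YY$ is connected, $R\XX \to R\YY$ is an equivalence. Now apply $L$ and Theorem \ref{T:image}.
\end{proof}

\section{$S^{1}$-spectra and $HP^{1}$-spectra}
\label{S:spectra}

\begin{proof}[Proof of Theorem \ref{T:S1}]
The two categories are the stabilizations of $H^{\Op}_{\bullet}(k)$ and $H_{\bullet}(k)$. The first is generated by the shifts of the compact objects $\Sigma^{\infty}U_{+}$ with $U$ in $\Op$, and their images are compact. In both categories
\[
[\Sigma^{\infty}U_{+},\Sigma^{m}\Sigma^{\infty}V_{+}] = \colim_{n}\,[\Sigma^{n}U_{+},\Sigma^{n+m}V_{+}].
\]
For $n+m \geq 1$ the terms on the right agree, by Proposition \ref{P:generators} and \eqref{E:unit}. So the stabilization of $L$ is fully faithful. Equivalently, the unit of its adjunction with restriction is an equivalence.
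\end{proof}

The scheme $HP^{1}$ is isomorphic to the quadric $x_{1}y_{1} + x_{2}y_{2} = e(1-e)$ \cite{ADF}. We point it at the origin. Let $\mathcal D$ be the $\infty$-category obtained from Zariski sheaves of spectra on $\Op$ by inverting this pointed object in the sense of \cite{R}.

\begin{lem}
\label{L:A1}
The map $\Aff^{1}_{+} \to S^{0}$ is an equivalence in $\mathcal D$.
\end{lem}

\begin{proof}
We must show that the object $\mathsf A = (\Aff^{1},0)$ vanishes. Let $i_{1},i_{2} \colon \mathsf A \to HP^{1}$ be the axes of $x_{1}$ and $x_{2}$, and let $r_{1},r_{2} \colon HP^{1} \to \mathsf A$ be these two coordinates. Then $r_{1}i_{1} = r_{2}i_{2} = 1$ and $r_{2}i_{1} = 0$.

Since $HP^{1}$ is invertible, its endomorphism $i_{1}r_{1}$ is multiplication by an endomorphism $\varepsilon$ of the unit object. Multiplication by $\varepsilon$ commutes with all maps. On $\mathsf A$ it therefore equals both $r_{1}(i_{1}r_{1})i_{1} = 1$ and $r_{2}(i_{1}r_{1})i_{2} = 0$.
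\end{proof}

\begin{proof}[Proof of Corollary \ref{C:HP1}]
By Lemma \ref{L:A1} we may impose $\Aff^{1}$-invariance before inverting $HP^{1}$. Then $HP^{1} \simeq T^{\wedge 2}$ by Lemma \ref{L:model}. The cyclic permutation of $T^{\wedge 3}$ is a product of elementary matrices, so it is homotopic to the identity. By \cite[Corollary 2.22]{R}, $\mathcal D$ is the category of $T$-spectra of $\Aff^{1}$-invariant Zariski sheaves of spectra on $\Op$.

Maps between its standard compact generators are colimits of maps between $T$-suspensions, as in $SH(k)$. So $\mathcal D \to SH(k)$ is fully faithful by Theorem \ref{T:S1}. By Theorem \ref{T:image} its image contains $T \wedge Y_{+}$ for every $Y$ in $\Sm$. The image is closed under colimits, shifts and $T$-desuspension, so it is all of $SH(k)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADF} A.~Asok, B.~Doran and J.~Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017).

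\bibitem{AHW1} A.~Asok, M.~Hoyois and M.~Wendt, \emph{Affine representability results in $\Aff^{1}$-homotopy theory I: vector bundles}, Duke Math. J. \textbf{166} (2017).

\bibitem{AHW2} A.~Asok, M.~Hoyois and M.~Wendt, \emph{Affine representability results in $\Aff^{1}$-homotopy theory II: principal bundles and homogeneous spaces}, Geom. Topol. \textbf{22} (2018).

\bibitem{BS} C.~Balwe and A.~Sawant, \emph{$R$-equivalence and $\Aff^{1}$-connectedness in anisotropic groups}, Int. Math. Res. Not. (2015).

\bibitem{Ba} J.~Banecki, \emph{Retract rational varieties are uniformly retract rational}, preprint (2024).

\bibitem{BF} A.~K. Bousfield and E.~M. Friedlander, \emph{Homotopy theory of $\Gamma$-spaces, spectra, and bisimplicial sets}, Lecture Notes in Math. \textbf{658}, Springer, 1978.

\bibitem{CH} U.~Choudhury and A.~Hogadi, \emph{The Hurewicz map in motivic homotopy theory}, Ann. K-Theory \textbf{7} (2022).

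\bibitem{CTHK} J.-L. Colliot-Th\'el\`ene, R.~Hoobler and B.~Kahn, \emph{The Bloch-Ogus-Gabber theorem}, Fields Inst. Commun. \textbf{16}, Amer. Math. Soc., 1997.

\bibitem{CTO} J.-L. Colliot-Th\'el\`ene and M.~Ojanguren, \emph{Espaces principaux homog\`enes localement triviaux}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem{DG} B.~Drew and M.~Gallauer, \emph{The universal six-functor formalism}, Ann. K-Theory \textbf{7} (2022), 599--649.

\bibitem{G} M.~Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem{Lam} T.~Y. Lam, \emph{Serre's problem on projective modules}, Springer, 2006.

\bibitem{Li} H.~Lindel, \emph{On the Bass-Quillen conjecture concerning projective modules over polynomial rings}, Invent. Math. \textbf{65} (1981).

\bibitem{Mai} D.~Maity, \emph{Birational algebraic topology}, arXiv:2606.22887.

\bibitem{M} F.~Morel, \emph{$\Aff^{1}$-algebraic topology over a field}, Lecture Notes in Math. \textbf{2052}, Springer, 2012.

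\bibitem{MV} F.~Morel and V.~Voevodsky, \emph{$\Aff^{1}$-homotopy theory of schemes}, Publ. Math. IH\'ES \textbf{90} (1999).

\bibitem{PW} I.~Panin and C.~Walter, \emph{On the motivic commutative ring spectrum $\BO$}, arXiv preprint (2010).

\bibitem{Q} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976).

\bibitem{R} M.~Robalo, \emph{$K$-theory and the bridge from motives to noncommutative motives}, Adv. Math. \textbf{269} (2015).

\bibitem{V} V.~Voevodsky, \emph{Cohomological theory of presheaves with transfers}, in Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. \textbf{143}, 2000.

\bibitem{Low} \emph{Low-rank geometric criteria for the six operations in motivic homotopy theory}, arXiv:2612.45259.

\bibitem{Hur1} \emph{The motivic Hurewicz map is finally epic}, arXiv:2612.22232.

\bibitem{Hur2} \emph{The motivic Hurewicz map and mixed Milnor symbols}, arXiv:2612.24342.

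\end{thebibliography}

\end{document}
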